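\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sf}{\mathcal{S}}
\newcommand{\Xe}{X_{\rm exp}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|_\kappa}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{\bf The cubic defocusing NLS equation with nonzero background:
well-posedness and orbital stability at the optimal regularity}
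\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the one-dimensional Gross--Pitaevskii equation is globally
well-posed at every negative Sobolev regularity $s>-1/2$, and that the
black soliton and all dark multi-solitons are orbitally stable for
$-1/2<s\le1$. For $s\le-1/2$ the flow is discontinuous and the black
soliton is unstable. The proofs rely on an explicit conserved sum of
squares, which is meaningful below $L^2$, and on a Liouville argument
for the transfer matrix of the Lax pair.
\end{abstract}

\section{Introduction}

In this work we identify the lowest regularity at which the black
soliton of the cubic defocusing nonlinear Schr\"odinger equation is
orbitally stable, and we show that all dark multi-solitons are stable
down to the same threshold. No Cauchy theory was available that far
down, so we also construct the flow. We use the Gross--Pitaevskii form
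\begin{equation}\label{gp}
  iq_t+q_{xx}\,=\,2(|q|^2-1)q,\qquad (x,t)\in\R\times\R,
\end{equation}
which is obtained from $i\psi_t+\psi_{xx}=|\psi|^2\psi$ by setting
$q(x,t)=e^{2it}\psi(\sqrt2x,2t)$. The black soliton is the stationary
solution $u_0(x)=\tanh x$. More generally, given
$-1<\mu_1<\dots<\mu_N<1$ and $y\in\R^N$, put $\beta_j=\arcsin\mu_j$,
$\nu_j=\cos\beta_j$, and
\begin{equation}\label{multi}
  Q_{\mu,y}(x)\,=\,1-2a^T\Bigl(\Gamma+\diag\bigl(e^{-2\nu_j(x-y_j)}\bigr)
  \Bigr)^{-1}a,\qquad a_j=e^{-i\beta_j/2},\quad
  \Gamma_{jk}=\frac1{\cos\frac{\beta_j+\beta_k}2}.
\end{equation}
Replacing $y_j$ by $y_j-2\mu_jt$ gives the dark $N$-soliton solutions
of \eqref{gp} \cite{ZS,FT}. For $N=1$ and $\mu=0$ we have
$Q_{0,y}=-u_0(\cdot-y)$. The energy
\[
  \HH(q)\,=\,\int_\R\Bigl(|q_x|^2+(|q|^2-1)^2\Bigr)\dd x
\]
is conserved, and $\HH(Q_{\mu,y})=\frac83\sum\nu_j^3$ \cite{FT}. The
numbers $\mu_j$ are eigenvalues of the Lax operator
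$L_q=\bigl(\begin{smallmatrix}i\partial_x&-iq\\ i\bar q&-i\partial_x
\end{smallmatrix}\bigr)$ at $q=Q_{\mu,y}$.

Orbital stability of the black soliton was established in the energy
space in \cite{BGSS,GS}, and for smooth localized perturbations in
\cite{GZ}. Gallay and Pelinovsky \cite{GP} gave an elementary proof at
the $H^2$ level, by exhibiting a higher-order conserved functional of
which $u_0$ is a local minimizer. Asymptotic stability of a single
soliton in the energy space is proved in \cite{BGS2,GS}. For several
solitons, \cite{BGS1} treats well-separated chains with nonzero,
ordered speeds, forward in time, and \cite{CJ} treats perturbations in
weighted Sobolev spaces. As for the Cauchy problem, the classical theory
\cite{Zh,Gallo,Gerard} covers finite energy data, and Koch and Liao
\cite{KL1,KL2} extended it to all regularities $s\ge0$. The recent works
\cite{KWXZ,Klaus} allow general nondecaying data, which however must be
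bounded functions. On the zero background, Harrop-Griffiths, Killip and
Vi\c{s}an \cite{HKV} reached the optimal range $s>-1/2$, and Koch and
Tataru \cite{KT2} proved stability of the bright multi-solitons in that
range. To our knowledge, neither result was known for \eqref{gp}. One
obstacle is that the potential term $|q|^2-1$, on which the conserved
energies of \cite{KL1,KL2} are modeled, has no meaning when $s<0$.

We first describe the function spaces. Fix an even function
$m\in C_c^\infty(-2,2)$ with $0\le m\le1$ and $m=1$ on $[-1,1]$. Let
$P_\ka$ be the Fourier multiplier with symbol $m(k/\ka)$, and $P=P_1$.
For $s\in\R$ we define
\[
  X^s\,=\,\bigl\{q\in\mathcal S'(\R)\,:\ q'\in H^{s-1}(\R),\
  |Pq|^2-1\in L^2(\R)\bigr\},\qquad X^\infty=\textstyle\bigcap_sX^s.
\]
Thus $X^1$ is the energy space, $X^2$ is the space used in \cite{GP},
and for $s\ge0$ we recover the spaces of \cite{KL1,KL2}. For
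$q_0\in X^\infty$, equation \eqref{gp} has a unique global solution
with $q-q_0\in C^\infty(\R;H^k)$ for all $k$ \cite{Zh,Gallo}. These
will be called \emph{smooth solutions}. We denote by $\Xe$ the set of
smooth functions that converge exponentially, together with all their
derivatives, to unimodular constants as $x\to\pm\infty$.

Our approach rests on a nonlinear low-pass filter. For $q\in X^\infty$
and $\ka>0$, the equation
\begin{equation}\label{filter}
  F'\,=\,2\Omega\,(F-q),\qquad \Omega=\sqrt{\ka^2+|F|^2},
\end{equation}
has exactly one solution $F=F_\ka$ defined on the whole line. Write
$\Omega=\Omega_\ka$, $\omega_\ka=\sqrt{\ka^2+1}$, and
\[
  E=F_{2\ka}-F_\ka,\qquad \Delta=\Omega_{2\ka}-\Omega_\ka,\qquad
  \Delta_\infty=\omega_{2\ka}-\omega_\ka .
\]
We shall see that $\Delta>|E|$, and that \eqref{gp} conserves the
nonnegative quantities
\begin{equation}\label{Bdef}
  B_\ka(q)=\int_\R b_\ka\dd x,\qquad
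  b_\ka=\frac{3\ka^2}{\Delta}\biggl(\frac{(\Delta-\Delta_\infty)^2}
  {\Delta_\infty}+\frac{\Delta_\infty|E|^2}{\Delta^2-|E|^2}\biggr).
\end{equation}
The density $b_\ka$ involves neither $q$ itself nor any derivative,
which is why it survives below $L^2$. The functional adapted to $X^s$ is
\begin{equation}\label{Lamdef}
  \Lambda_\ka(q)\,=\,\sum_{j\ge0}\ka_j^{2s}B_{\ka_j}(q),\qquad
  \ka_j=2^j\ka,
\end{equation}
and the multi-solitons are its minimizers at fixed eigenvalues.

\begin{proposition}\label{prop-main}
Let $-1/2<s<0$, and let $\ka$ be large enough, depending only on $s$.
If $p\in\Xe$ and $\mu_1<\dots<\mu_N$ are eigenvalues of $L_p$ in
$(-1,1)$, then $e:=\Lambda_\ka(p)-\Lambda_\ka(Q_{\mu,0})\ge0$. If
$e\le c$, there exist $y\in\R^N$ and a real function $\alpha$ such that
\[
  p=e^{i\alpha}(Q_{\mu,y}+W),\qquad
  \|\alpha'\|_{L^2}^2+\|W\|_{H^s}^2\,\le\,Ce.
\]
The constants $c,C>0$ depend only on $s,\ka,\mu$, and are locally
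uniform in $\mu$.
\end{proposition}

To state the main results, we equip $X^s$ with the distance
\[
  d_s(p,q)\,=\,\|p'-q'\|_{H^{s-1}}+\bigl\||Pp|^2-|Pq|^2\bigr\|_{L^2}
  +\|Pp-Pq\|_{L^2(-1,1)},
\]
which is modeled on those of \cite{BGSS,GP}. Since $P_nq\to q$, the
space $X^\infty$ is dense in $X^s$. A subset of $X^s$ is called
\emph{bounded} if $\|q'\|_{H^{s-1}}+\||Pq|^2-1\|_{L^2}$ is bounded on it.

\begin{theorem}\label{thm-wp}
Let $-1/2<s<0$. The map $(t,q_0)\mapsto q(\cdot,t)$, defined for smooth
solutions of \eqref{gp}, has a unique continuous extension
$\Sf:\R\times X^s\to X^s$. The maps $\Sf_t$ form a group, the union of
the trajectories issued from a bounded set is bounded, and every
trajectory belongs to $L^2_{\rm loc}(\R^2)$.
\end{theorem}

\begin{theorem}\label{thm-stab}
Let $-1/2<s\le1$, and let $Q=Q_{\mu,y_0}$ be any multi-soliton. For
every $\epsilon>0$ there is $\delta>0$ with the following property. If
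$q_0\in X^s$ and $d_s(q_0,Q)\le\delta$, then for each $t\in\R$ there
exist $y\in\R^N$ and a real function $\alpha$ such that
\begin{equation}\label{final}
  \Sf_tq_0\,=\,e^{i\alpha}\bigl(Q_{\mu,y}+W\bigr),\qquad
  \|\alpha'\|_{L^2}+\|W\|_{H^s}\,\le\,\epsilon .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm-black}
Let $s\le1$. The black soliton is orbitally stable in $X^s$ if and only
if $s>-1/2$. More precisely, put
$\operatorname{dist}_s(q)=\inf_{\theta,\xi\in\R}
d_s(e^{i\theta}q(\cdot+\xi),u_0)$.\\[1mm]
{\bf a)} If $s>-1/2$, then
$\sup_{t\in\R}\operatorname{dist}_s(\Sf_tq_0)\to0$ as $d_s(q_0,u_0)\to0$.
\\[1mm]
{\bf b)} If $s\le-1/2$, there exist smooth solutions $q_n$ and times
$t_n\to0$ such that $d_s(q_n(0),u_0)\to0$ and
$\liminf\operatorname{dist}_s(q_n(t_n))>0$. In particular,
Theorem~\ref{thm-wp} fails.
\end{theorem}

\begin{remark}
As in \cite{HKV}, rough solutions are understood as limits of smooth
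ones, and uniqueness is asserted in that class only. For $s\ge0$,
$\Sf_t$ denotes the restriction of the flow of Theorem~\ref{thm-wp}. On
$X^1$ it is the usual finite energy flow, because the latter is
continuous with respect to $H^1$ perturbations of the data
\cite{Gallo,Gerard}.
\end{remark}

\begin{remark}
Theorem~\ref{thm-stab} appears to be new even in the energy space. The
solitons need not be separated or ordered, one of them may be black,
and the estimate holds through all collisions. The function $\alpha$
accounts for the slow drift of the phase which is already present for
one soliton \cite{GP}.
\end{remark}

\begin{remark}
Building Sobolev energies from the transmission coefficient at
imaginary spectral parameters is the method of
\cite{KT1,KVZ,KL1}; see also \cite{BD}. Local smoothing is derived from
a microscopic conservation law, as in \cite{HKV}, but we do not use the
commuting flows of that paper. They are replaced by a
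Phragm\'en--Lindel\"of argument in the spirit of Bennewitz's proof of
the Borg--Marchenko theorem \cite{Ben}. Weyl functions are used in a
different way to construct flows in \cite{KWXZ}. Reducing the stability
of solitons to that of the background by Darboux transformations is the
strategy of \cite{MP,KT2}, and Proposition~\ref{prop-main} is an
analogue of the variational principle of \cite{KV} for the KdV equation.
The mechanism behind Theorem~\ref{thm-black}\,b) is the one found on the
zero background in \cite{CCT,Kis,HKV}.
\end{remark}

The paper is arranged as follows. Section~\ref{sec-pos} shows that the
functionals \eqref{Bdef}, \eqref{Lamdef} are conserved, positive and
coercive. Theorem~\ref{thm-wp} is proved in Section~\ref{sec-cauchy},
and Proposition~\ref{prop-main} in Section~\ref{sec-mod}.
Section~\ref{sec-stab} contains the proofs of Theorems~\ref{thm-stab}
and \ref{thm-black}.

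\section{Positivity and coercivity of the conserved functionals}
\label{sec-pos}

Equation \eqref{gp} is the compatibility condition for the Lax pair
\cite{ZS}
\begin{equation}\label{lax}
  u_x=\begin{pmatrix}-i\la&q\\ \bar q&i\la\end{pmatrix}u,\qquad
  u_t=\begin{pmatrix}-2i\la^2-i(|q|^2-1)&2\la q+iq_x\\
  2\la\bar q-i\bar q_x&2i\la^2+i(|q|^2-1)\end{pmatrix}u,
\end{equation}
whose first equation is $L_qu=\la u$. We recall some Weyl theory
\cite{CG} for $q\in X^\infty$ and $\Im\la>0$. Up to a constant factor,
$L_qu=\la u$ has one solution in $L^2(0,\infty)$ and one in
$L^2(-\infty,0)$. They are proportional to $(f,1)^T$ and $(1,g)^T$,
where $f,g$ are holomorphic in $\la$ and $|f|,|g|<1$. The reflection
$q(x)\mapsto-\bar q(-x)$ exchanges $f$ and $g$. We have
\begin{equation}\label{ric}
  f_x=-2i\la f+q-\bar qf^2,\qquad
  (|f|^2)_x=4\Im\la\,|f|^2+2(1-|f|^2)\Re(\bar qf).
\end{equation}
The flux $\Phi=|u_2|^2-|u_1|^2$ of a solution obeys
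$\Phi_x=-2\Im\la\,|u|^2$, so $f$ is the only global solution of
\eqref{ric} with values in the unit disk. The second identity in
\eqref{ric} gives $|f|_x\ge2\Im\la\,|f|-|q|$, hence
\begin{equation}\label{fbound}
  |f(x,\la)|\,\le\,\int_0^\infty e^{-2\Im\la\,z}|q(x+z)|\dd z .
\end{equation}
For $\la=i\ka$, the substitution
\begin{equation}\label{subst}
  F=\frac{-2\ka f}{1-|f|^2},\qquad
  \Omega=\ka\,\frac{1+|f|^2}{1-|f|^2},\qquad f=\frac{-F}{\ka+\Omega}
\end{equation}
turns \eqref{ric} into \eqref{filter}, and the flux $\Phi_\ka$ of the
solution in $L^2(0,\infty)$ satisfies $(\log\Phi_\ka)_x=-2\Omega_\ka$.

\begin{lemma}\label{lem-id}
Let $q\in X^\infty$, $\ka>0$, and $J=\Delta^2-|E|^2$. Then $\Delta>|E|$
and
\begin{equation}\label{bid}
  b_\ka\,=\,\partial_x\Bigl(\omega_\ka\log\Phi_\ka-\omega_{2\ka}
  \log\Phi_{2\ka}-\tfrac12\Delta_\infty\log J\Bigr)-6\ka^2 .
\end{equation}
\end{lemma}

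\begin{proof}
We have $J=5\ka^2-2Z$, where
$Z=\Omega_\ka\Omega_{2\ka}-\Re(F_\ka\bar F_{2\ka})$. By \eqref{subst},
$Z/(2\ka^2)$ is the hyperbolic cosine of the hyperbolic distance between
$f(x,i\ka)$ and $f(x,2i\ka)$. The map $f(x,\cdot)$ is not a M\"obius
bijection onto the disk, since $f(x,i\ka)\to0$ as $\ka\to\infty$. The
Schwarz--Pick lemma thus gives $Z/(2\ka^2)<5/4$, that is $J>0$. With
$\Sigma=\Omega_\ka+\Omega_{2\ka}$, we have
$3\ka^2=\Delta\Sigma-(|F_{2\ka}|^2-|F_\ka|^2)\le(\Delta+|E|)\Sigma$.
Therefore $\Delta>|E|$.

Next, \eqref{filter} implies $\Omega'=2|F|^2-2\Re(\bar Fq)$. The terms
containing $q$ cancel in the derivative of $Z$, and we find
$Z'=2\Sigma Z-2\ka^2\Omega_{2\ka}-8\ka^2\Omega_\ka$, or equivalently
$J'=2\Sigma J-6\ka^2\Delta$. Since
$2\omega_{2\ka}\Omega_{2\ka}-2\omega_\ka\Omega_\ka
=3\ka^2\Delta/\Delta_\infty+\Delta_\infty\Sigma$, the right-hand side of
\eqref{bid} equals
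$3\ka^2(\Delta/\Delta_\infty+\Delta_\infty\Delta/J-2)$, which is $b_\ka$.
\end{proof}

We now turn to rough potentials. \emph{Until the end of
Section~\ref{sec-mod}, $s\in(-1/2,0)$ is fixed.} The implicit constants
in $\lesssim$ and $\approx$ are independent of $\ka\ge1$. Let
$\A=\{F\in L^\infty:F'\in H^s\}$, and
\[
  \|v\|_{\sigma,\ka}^2=\int_\R(k^2+\ka^2)^\sigma|\hat v(k)|^2\dd k,\qquad
  \tn F=\|F\|_{L^\infty}+\ka^{-1/2-s}\|F'\|_{s,\ka}.
\]
We use three standard facts, which reduce to $\ka=1$ by scaling.
\begin{itemize}
\item[(P1)] $\A$ is a Banach algebra, stable under composition with
smooth functions. Moreover
$\tn v\lesssim\ka^{-1/2-s}\|v\|_{1+s,\ka}$, and
$\|Fv\|_{\sigma,\ka}\lesssim\tn F\|v\|_{\sigma,\ka}$ for $|\sigma|\le1+s$.
\item[(P2)] If $F_n$ is bounded in $\A$ and converges to $F$ in
distributions, then $F_nv\to Fv$ in $H^\sigma$ for all $v\in H^\sigma$,
$|\sigma|<1+s$.
\item[(P3)] $|\int_Iv_1v_2\dd x|\lesssim\ka^{-1-2s}\|v_1\|_{1+s,\ka}
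\|v_2\|_{s,\ka}$ for every interval $I$, bounded or not.
\end{itemize}
Indeed, (P1) follows from the description of $H^{1+s}$ by differences
and the inclusion $\A\subset W^{1,\infty}+H^{1+s}$, where $1+s>1/2$.
Property (P2) holds for $v\in C_c^\infty$ by compactness, and in general
by density. Property (P3) holds because indicator functions of
intervals are multipliers of $H^{-s}$.

The size of $q\in X^s$ at the scale $\ka$ is measured by
\[
  h_\ka=\|q'\|_{s-1,\ka},\qquad
  \rho_\ka^2=h_\ka^2+\ka^{2s-2}\bigl\||P_\ka q|^2-1\bigr\|_{L^2}^2,\qquad
  \eta_\ka=\ka^{-1}+\bigl(\ka^{-1/2-s}\rho_\ka\bigr)^{1/2}.
\]
We write $q_n\wto q$ if $q_n$ is bounded in $X^s$ and converges to $q$
in distributions. Bounded sequences have such convergent subsequences,
and $\rho_\ka$ is lower semicontinuous along them.

\begin{lemma}\label{lem-lin}
{\bf a)} If $\eta_\ka\le1$, then $\tn{P_\ka q}\lesssim\ka\eta_\ka$, and
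for $\ka'\ge\ka/2$ we have $\rho_{\ka'}\lesssim\rho_\ka$ and
$\eta_{\ka'}\lesssim(\ka/\ka')^{(1+2s)/4}\eta_\ka$.\\[1mm]
{\bf b)} As $\ka\to\infty$, we have $\rho_\ka=h_\ka+o(1)$ and
$\eta_\ka\to0$, uniformly on bounded sets.\\[1mm]
{\bf c)} If $\rho_\ka\le A$, then $\rho_1\le C(\ka,A)\rho_\ka$.
\end{lemma}

\begin{proof}
Every interval of length $1/\ka$ contains a point where
$|P_\ka q|^2\le1+\ka^{3/2-s}\rho_\ka$, and the oscillation of $P_\ka q$
on it is $\mathcal O(\ka^{1/2-s}h_\ka)$. Hence
$\tn{P_\ka q}\lesssim\ka(\eta_\ka+\eta_\ka^2)$. For $\ka'\ge\ka/2$, the
function $v=P_{\ka'}q-P_\ka q$ satisfies
$\|v\|_{1+s,\ka'}\lesssim\ka'h_\ka$. Expanding $|P_\ka q+v|^2$, we get
\[
  \ka'^{\,s-1}\bigl\||P_{\ka'}q|^2-1\bigr\|_{L^2}\lesssim
  (\ka/\ka')^{1-s}\rho_\ka+\bigl(\|P_\ka q\|_{L^\infty}/\ka'
  +\ka'^{\,-1/2-s}h_\ka\bigr)h_\ka .
\]
This gives a), and also b) if we take $\ka=1$. Part c) follows by
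expanding $|Pq|^2$ around $P_\ka q$ in the same way.
\end{proof}

The linear counterpart of $F_\ka$ is $F^0_\ka=2\ka R_\ka q$, where
$R_\ka=(2\ka-\partial_x)^{-1}$. Note that $q-F_\ka^0=-R_\ka q'$.

\begin{lemma}\label{lem-filter}
There is $\eta_0>0$ such that, if $q\in X^s$ and $\eta_\ka\le\eta_0$,
equation \eqref{filter} has a unique solution $F_\ka=F_\ka^0+G_\ka$ with
$\|G_\ka\|_{1+s,\ka}\le\eta_0^2\ka^{3/2+s}$. It satisfies
\begin{equation}\label{Fest}
  \tn{F_\ka}\lesssim\ka\eta_\ka,\quad
  \|G_\ka\|_{1+s,\ka}\lesssim\eta_\ka^2\ka h_\ka,\quad
  \|F_\ka-P_\ka q\|_{1+s,\ka}+\|F_\ka'\|_{s,\ka}\lesssim\ka h_\ka .
\end{equation}
If $q_n\wto q$ and $\eta_\ka(q_n)\le\eta_0$, then
$F_\ka[q_n]\to F_\ka[q]$ locally uniformly.
\end{lemma}

\begin{proof}
Comparing symbols, we find
$\|F^0-P_\ka q\|_{1+s,\ka}\lesssim\ka h_\ka$ and
$\|q-F^0\|_{s,\ka}\lesssim h_\ka$, hence
$\tn{F^0}\lesssim\ka\eta_\ka$. Equation \eqref{filter} is equivalent to
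\begin{equation}\label{fix}
  G\,=\,2R_\ka\bigl[(\Omega-\ka)(q-F^0-G)\bigr].
\end{equation}
On the given ball we have $\tn F\lesssim\ka\eta_0$. By (P1),
$\tn{\Omega-\ka}\lesssim\tn F^2/\ka$, and $\Omega$ is a Lipschitz
function of $F\in\A$ with constant $\mathcal O(\eta_0)$. The right-hand
side of \eqref{fix} is therefore bounded in $\|\cdot\|_{1+s,\ka}$ by
$C\ka^{-2}\tn F^2(\ka h_\ka+\|G\|_{1+s,\ka})$, and its Lipschitz constant
is $\mathcal O(\eta_0^2)$. It is thus a contraction of the ball. The same
bound gives first $\|G\|_{1+s,\ka}\lesssim\ka h_\ka$, and then
\eqref{Fest}.

If $q_n\wto q$, a subsequence of $F_\ka[q_n]$ converges locally
uniformly and in $H^{-s}_{\rm loc}$, as do the corresponding $\Omega$'s.
We can pass to the limit in \eqref{filter}, and uniqueness identifies
the limit.
\end{proof}

For $q\in X^\infty$ the two definitions of $F_\ka$ agree, by the
uniqueness of the global solution of \eqref{filter}. If $\eta_\ka$ is
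small, then $|F_\ka|+|F_{2\ka}|\ll\ka$, so that \eqref{Bdef} makes sense
for all $q\in X^s$. In the next statement, a superscript $(r)$ means
that $s$ is replaced by $r$ in the definitions of $h_\ka$, $\rho_\ka$
and $\Lambda_\ka$. The case $r\ne s$ is only needed at the end of
Section~\ref{sec-stab}.

\begin{proposition}\label{prop-coer}
Let $s\le r<1$. There is $\eta_1>0$ such that, if $q\in X^r$ and
$\eta_\ka\le\eta_1$, then $\eta_{\ka'}\le\eta_0$ for all $\ka'\ge\ka$,
and
\begin{equation}\label{coer}
  b_\ka\approx|E|^2+\ka^{-2}(|F_\ka|^2-1)^2,\qquad
  \Lambda^{(r)}_\ka(q)\approx\rho^{(r)}_\ka(q)^2 .
\end{equation}
\end{proposition}

\begin{proof}
The first claim follows from Lemma~\ref{lem-lin}. As $\Delta$,
$\Delta_\infty$ and $\sqrt J$ are all comparable to $\ka$, we have
$b_\ka\approx(\Delta-\Delta_\infty)^2+|E|^2$. Moreover
\[
  \Delta-\Delta_\infty=\phi(|F_\ka|^2)-\phi(1)+\mathcal O(|E|),\qquad
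  \phi(z)=\sqrt{4\ka^2+z}-\sqrt{\ka^2+z},
\]
and $-\phi'\approx1/\ka$ on $[0,\ka^2]$. This proves the pointwise
estimate. The same estimate holds at each scale $\ka_j$, so that
$\Lambda_\ka^{(r)}\approx\sum(e_j^2+m_j^2)$, where
\[
  e_j=\ka_j^r\|F_{\ka_{j+1}}-F_{\ka_j}\|_{L^2},\qquad
  m_j=\ka_j^{r-1}\bigl\||F_{\ka_j}|^2-1\bigr\|_{L^2}.
\]
Since $m_{j+1}\le2^{r-1}m_j+Ce_j$, we obtain
$\Lambda_\ka^{(r)}\approx m_0^2+\sum e_j^2$.

Let $e_j^0$ be defined like $e_j$, with $F^0$ in place of $F$. The
symbol of $F^0_{2\ka}-F^0_\ka$ has modulus comparable to
$\ka|k|/(\ka^2+k^2)$, and summing over $j$ gives
$\sum(e_j^0)^2\approx(h_\ka^{(r)})^2$. By \eqref{Fest},
\[
  \ka_j^r\|G_{\ka_j}\|_{L^2}\lesssim\eta_{\ka_j}^2\ka_j^{r-s}h_{\ka_j}
  \le\eta_{\ka_j}^2h_\ka^{(r)},
\]
and $\sum\eta_{\ka_j}^4\lesssim\eta_\ka^4$ by Lemma~\ref{lem-lin}. Hence
$\sum e_j^2\approx(h_\ka^{(r)})^2$ if $\eta_1$ is small. Finally,
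\eqref{Fest} shows that $m_0$ differs from
$\ka^{r-1}\||P_\ka q|^2-1\|_{L^2}$ by $\mathcal O(\eta_\ka h_\ka^{(r)})$.
\end{proof}

Now let $q$ be a smooth solution of \eqref{gp}. For fixed $t$ and $\la$,
the propagator of the second equation in \eqref{lax} is bounded, with
bounded inverse, uniformly in $x$. It therefore preserves square
integrability on each half-line. In particular, the eigenvalues of
$L_{q(t)}$ do not depend on $t$. Also, for $\Im\la>0$, the system
\eqref{lax} has a solution $e^D(f,1)^T$ with $D(0,0,\la)=0$, and
\begin{equation}\label{Deq}
\begin{split}
  D_x=i\la+\bar qf,\qquad
  D_t-2i\la^2&=i(|q|^2-1)+(2\la\bar q-i\bar q_x)f\\
  &=i(2|q|^2-1)+4\la\bar qf-i(\bar qf)^2-i(\bar qf)_x .
\end{split}
\end{equation}

\begin{corollary}\label{cor-apriori}
Let $s\le r<1$ and $A>0$. There is $\ka_0\ge1$ such that every smooth
solution with $\rho_1(q(0))\le A$ satisfies, for all $t\in\R$ and
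$\ka\ge\ka_0$,
\[
  \eta_\ka(q(t))\le\eta_1,\qquad B_\ka(q(t))=B_\ka(q(0)),\qquad
  \rho^{(r)}_\ka(q(t))\lesssim\rho^{(r)}_\ka(q(0)).
\]
\end{corollary}

\begin{proof}
Consider a time interval on which $\eta_\ka\le\eta_1$, and a scale
$\ka'\ge\ka$. As $|x|\to\infty$ we have $|q|\to1$, $q_x\to0$ and
$F_{\ka'}-q\to0$. So $|f|$ and $J$ tend to constants that do not depend
on time, and \eqref{Deq} gives
\begin{equation}\label{Dlim}
  D_t(x,t,i\ka')\longrightarrow-2i\ka'\omega_{\ka'}\qquad(|x|\to\infty),
\end{equation}
boundedly in $t$. As $\Phi=e^{2\Re D}(1-|f|^2)$, integration of
\eqref{bid} shows that $B_{\ka'}$ is constant on this time interval.
Then \eqref{coer} gives $\rho_\ka(q(t))\lesssim\rho_\ka(q(0))$, and
likewise for $\rho_\ka^{(r)}$. For large $\ka_0$, Lemma~\ref{lem-lin}
makes $\eta_\ka(q(0))$ as small as we wish, and the usual continuity
argument shows that the interval is $\R$.
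\end{proof}

The last result of this section upgrades weak convergence.

\begin{lemma}\label{lem-conv}
Assume that $q_n\wto q$ and $\eta_\ka(q_n)\le\eta_1$. Then
$B_\ka(q)\le\liminf B_\ka(q_n)$. Moreover, $q_n\to q$ in $X^s$ if and
only if
\[
  B_\ka(q_n)\to B_\ka(q)\qquad\hbox{and}\qquad
  \lim_{\ka'\to\infty}\sup_nh_{\ka'}(q_n)=0.
\]
In that case $\Lambda_\ka(q_n)\to\Lambda_\ka(q)$.
\end{lemma}

\begin{proof}
We use the index $n$ for the quantities built from $q_n$. The densities
converge pointwise by Lemma~\ref{lem-filter}, so the first claim is
Fatou's lemma. By \eqref{coer} and dominated convergence,
$B_\ka(q_n)\to B_\ka(q)$ if and only if
\begin{equation}\label{L2conv}
  E_n\to E\quad\hbox{and}\quad|F_{\ka,n}|^2-1\to|F_\ka|^2-1
  \qquad\hbox{in }L^2 .
\end{equation}
Put $w=q-F_\ka$ and $K=2R_\ka(\Omega_\ka-\ka)$. By \eqref{fix},
$G_\ka=Kw$ and $(1+K)w=-R_\ka q'$. Let $\sigma\in(-1/2,s]$. The operators
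$K_n$ have norm at most $1/2$ for $\|\cdot\|_{\sigma,\ka}$, and by (P2)
they converge strongly to $K$ as maps from $H^\sigma$ to $H^{1+\sigma}$.
Consequently,
\begin{equation}\label{equiv}
  q_n'\to q'\hbox{ in }H^{\sigma-1}\quad\Longleftrightarrow\quad
  w_n\to w\hbox{ in }H^\sigma .
\end{equation}
When this holds, $F_{\ka,n}-Pq_n$ converges in $H^{1+\sigma}$, and so
does $F_{2\ka,n}-Pq_n$. Then $E_n$ and $|F_{\ka,n}|^2-|Pq_n|^2$ converge
in $L^2$. This proves that convergence in $X^s$ implies \eqref{L2conv}.
It clearly implies the condition on $h_{\ka'}$. The convergence of
$\Lambda_\ka$ follows, since the tails of the series are uniformly small
by \eqref{coer} and Lemma~\ref{lem-lin}.

Conversely, assume \eqref{L2conv} and take $\sigma<s$. As $E_n$ is
bounded in $H^{1+s}$, it converges in $H^{1+\sigma}$. Subtracting the
equations \eqref{filter} for $\ka$ and $2\ka$, we find
\[
  w\,=\,\frac{2\Omega_{2\ka}E-E'}{2\Delta}.
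\]
Hence $w_n\to w$ in $H^\sigma$ by (P2), and \eqref{equiv} gives
$q_n'\to q'$ in $H^{\sigma-1}$. The condition on $h_{\ka'}$ improves this
to convergence in $H^{s-1}$. Finally, $|Pq_n|^2-1$ converges in $L^2$
because $|F_{\ka,n}|^2-1$ and $|F_{\ka,n}|^2-|Pq_n|^2$ do.
\end{proof}

\section{The Cauchy problem}\label{sec-cauchy}

In this section we consider smooth solutions with $\rho_1(q(0))\le A$,
and all constants may depend on $A$. By Corollary~\ref{cor-apriori} and
Lemma~\ref{lem-lin}, $\rho_\ka(q(t))\lesssim1$ for all $t$ and $\ka\ge1$.
It follows from \eqref{subst} and \eqref{Fest} that
\begin{equation}\label{fsmall}
  |f(x,t,i\ka)|+|g(x,t,i\ka)|\lesssim\ka^{-(1+2s)/4}\qquad(\ka\ge\ka_0).
\end{equation}
We enlarge $\ka_0$ so that the left-hand side is at most $1/2$. We first
prove a local smoothing estimate, together with a bound on the phase
\[
  \theta_\ka(x,t)\,=\,\Im D(x,t,i\ka)+2\ka\omega_\ka t .
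\]

\begin{lemma}\label{lem-smooth}
For every $R\ge1$ and $\ka\ge2\ka_0$,
\begin{equation}\label{smooth}
  \sup_{y\in\R}\int_{-R}^R\int_y^{y+1}|q|^2\dd x\dd t\le C_R,\qquad
  \sup_{|x|,|t|\le R}|\theta_\ka(x,t)|\le C_R\,\ka^{-1-2s}.
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{Deq}, \eqref{subst} and \eqref{filter} we obtain
\[
  \partial_x\theta_\ka=-\frac{\Im(\bar F_\ka F_\ka')}
  {2\Omega_\ka(\Omega_\ka+\ka)}.
\]
This density is not integrable in general, but its nonintegrable part
cancels between two values of $\ka$. Set
\[
  c_\ka=\frac1{2\omega_\ka(\omega_\ka+\ka)}\approx\ka^{-2},\qquad
  \Theta=\theta_\ka-\frac{c_\ka}{c_{\ka_0}}\theta_{\ka_0},\qquad
  V=F_\ka-F_{\ka_0}.
\]
Then
\begin{equation}\label{Thetax}
  -\Theta_x=c_\ka\Im\bigl(\bar V(F_\ka+F_{\ka_0})'\bigr)
  +c_\ka\Im(\bar F_{\ka_0}V)'+\zeta_\ka-\frac{c_\ka}{c_{\ka_0}}\zeta_{\ka_0},
\end{equation}
where $\zeta_\ka=a_\ka(|F_\ka|^2-1)\Im(\bar F_\ka F_\ka')$ and
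$a_\ka\in\A$ satisfies $\tn{a_\ka}\lesssim\ka^{-4}$. By \eqref{Fest},
\[
  \tn{F_\ka}+\|F_\ka'\|_{s,\ka}+\|F_{\ka_0}'\|_{s,\ka}+\|V\|_{1+s,\ka}
  \lesssim\ka,\qquad\bigl\||F_\ka|^2-1\bigr\|_{1+s,\ka}\lesssim\ka^2 .
\]
Using (P1) and (P3), we see that the integral $I(x,t)$ of \eqref{Thetax}
over $(x,\infty)$ is $\mathcal O(\ka^{-1-2s})$, uniformly in $(x,t)$. The
function $\Theta-I$ does not depend on $x$. It does not depend on $t$
either, because $I(x,t)\to0$ and, by \eqref{Dlim},
$\Theta(x,t)-\Theta(x,0)\to0$ as $x\to+\infty$. Since $\Theta(0,0)=0$,
we conclude that
\begin{equation}\label{Theta}
  \sup_{x,t}|\Theta(x,t)|\lesssim\ka^{-1-2s}.
\end{equation}

For $\ka\in\{\ka_0,2\ka_0\}$, the last expression in \eqref{Deq} gives
\begin{equation}\label{thetat}
  \partial_t\theta_\ka=2|q|^2-\Re\bigl((\bar qf)^2\bigr)
  -\partial_x\Re(\bar qf)+\mathcal O(1+|q|).
\end{equation}
Take $\ka=2\ka_0$ in the definition of $\Theta$. As $|f|\le1/2$ and
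$c_{2\ka_0}/c_{\ka_0}\le1/2$, we get
\[
  \Theta_t\,\ge\,\tfrac58|q|^2-C(1+|q|)-\partial_xZ,\qquad|Z|\le|q|.
\]
We multiply by $\sech(x-y)$, integrate over $\R\times[-R,R]$, and use
\eqref{Theta}. This proves the first bound in \eqref{smooth}.

That bound and \eqref{thetat} control the variation in time of the
average of $\theta_{\ka_0}$ against a fixed bump function of $x$. At
fixed time, the oscillation of $\theta_{\ka_0}$ on bounded intervals is
controlled by (P3). Hence $|\theta_{\ka_0}|\le C_R$ for $|x|,|t|\le R$,
and the second bound follows from \eqref{Theta}.
\end{proof}

Let $T(x,t,\la)$ be the fundamental matrix of \eqref{lax} with
$T(0,0,\la)=1$. It is entire in $\la$, has determinant one, and satisfies
\begin{equation}\label{sym}
  T(\la)=\sigma_1\overline{T(\bar\la)}\sigma_1,\qquad
  \sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation}
For $\Im\la>0$ we have
\begin{equation}\label{Tfact}
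  T=\Psi\begin{pmatrix}e^{-D}\det\Psi_0/\det\Psi&0\\0&e^D\end{pmatrix}
  \Psi_0^{-1},\qquad\Psi=\begin{pmatrix}1&f\\g&1\end{pmatrix},\quad
  \Psi_0=\Psi|_{x=t=0}.
\end{equation}
By a \emph{ray} we mean a set $\{re^{i\gamma}:r\ge\ka_0\}$ with
$0<\gamma<\pi$.

\begin{lemma}\label{lem-T}
Let $|x|,|t|\le R$, and $Y=\Re(D-i\la x-2i\la^2t)$. Then
$\|T\|\le\exp(C_R(1+|\la|^2))$ for all complex $\la$. The quantities
$Y$ and $(1-|f|^2)^{-1}$ are bounded on each ray and on each compact
subset of the upper half-plane, with bounds independent of the solution.
\end{lemma}

\begin{proof}
Let $\ell(\la)=\sup_{x,t}|\log(1-|f|^2)|$. We apply the Schwarz--Pick
lemma and \eqref{fsmall}. With base point $i|\la|$, it shows that $\ell$
is bounded on each ray. With base point $i\ka_0$, it gives
$\ell(\la)\lesssim\log(2+(1+|\la|^2)/\Im\la)$.

By \eqref{ric} and \eqref{Deq}, the function $Y+\frac12\log(1-|f|^2)$ is
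nonincreasing in $x$. This allows us to compare pointwise values with
averages. Let $\chi\ge0$ be smooth, supported in $[-1,1]$, with integral
one, and let $\bar Y(\cdot,t)=\chi*Y(\cdot,t)$. Since $Y(0,0)=0$,
\[
  \bar Y(x+1,t)-\bar Y(-1,0)-\ell\,\le\,Y(x,t)\,\le\,
  \bar Y(x-1,t)-\bar Y(1,0)+\ell .
\]
After an integration by parts, \eqref{Deq} yields
\[
  |\partial_x\bar Y(x,t)|+|\partial_t\bar Y(x,t)|\lesssim
  \int_{x-1}^{x+1}\Bigl(|q|^2+(1+|\la|)|q||f|\Bigr)\dd z .
\]
We join $(\mp1,0)$ to $(x\pm1,t)$ by two segments meeting at $(0,R+1)$.
Along them $|\mathrm dx/\mathrm dt|\le R+1$, so the variation of $\bar Y$
is bounded by a space-time integral over a compact set
$\mathcal K\subset\R^2$ depending only on $R$. By \eqref{smooth},
\eqref{fbound} and $|f|<1$, we have $\|q\|_{L^2(\mathcal K)}\le C_R$ and
$\|f\|_{L^2(\mathcal K)}\le C_R/(1+\Im\la)$. Therefore
\[
  |Y|\,\le\,\ell(\la)+C_R\,\frac{1+|\la|}{1+\Im\la},
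\]
which proves the claims on $Y$. As $|\det\Psi|\ge\frac12(1-|f|^2)$, we
deduce from \eqref{Tfact} and \eqref{sym} that
$\log\|T\|\le C_R(1+|\la|^2+\log^+|\Im\la|^{-1})$ off the real axis. The
left-hand side is subharmonic, and averaging over unit disks removes the
logarithm.
\end{proof}

We can now show that the flow is weakly continuous.

\begin{proposition}\label{prop-weak}
Let $q_n$ be smooth solutions with $q_n(0)\wto q_0$, and let $t_n\to t$.
Then $q_n(t_n)$ converges weakly to an element $\Sf_tq_0\in X^s$ which
depends only on $t$ and $q_0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem-filter} and the reflection symmetry, the matrices
$\Psi_{0,n}(i\ka)$ converge for all $\ka\ge\ka_0$. By Vitali's theorem,
$\Psi_{0,n}$ converges in the upper half-plane to some $\Psi_0$. Fix
$x\in\R$. By Lemma~\ref{lem-T}, the functions $T_n$, $\Psi_n$ and
$e^{\pm D_n}$, evaluated at $(x,t_n)$, form normal families in $\la$. Let
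$(T,\Psi,h)$ and $(\tilde T,\tilde\Psi,\tilde h)$ be the limits of
$(T_n,\Psi_n,e^{D_n})$ along two subsequences.

The matrix $Z=\tilde TT^{-1}$ is entire, of order at most two. In the
upper half-plane, the common factor $\Psi_0$ cancels in \eqref{Tfact},
and
\[
  Z=\tilde\Psi\begin{pmatrix}(h/\tilde h)\det\Psi/\det\tilde\Psi&0\\
  0&\tilde h/h\end{pmatrix}\Psi^{-1}.
\]
The exponential $e^{i\la x+2i\la^2t}$ also cancels in $\tilde h/h$. Hence
Lemma~\ref{lem-T} shows that $Z$ is bounded on each ray, and by
\eqref{sym} on the conjugate rays. The half-lines
$\arg\la=\pi/8+j\pi/4$ cut the plane into sectors of opening $\pi/4$. By
the Phragm\'en--Lindel\"of and Liouville theorems, $Z$ is constant.

Now let $\la=i\ka$ and $\ka\to\infty$. By \eqref{fsmall}, $\Psi$ and
$\tilde\Psi$ tend to the identity, so that $Z=\diag(1/z,z)$ with
$z=\lim\tilde h/h$. The symmetry \eqref{sym} gives $|z|=1$, and the
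second bound in \eqref{smooth} gives $z=1$. Thus $\tilde T=T$, and
$\tilde\Psi=\Psi$ by \eqref{Tfact}.

It follows that $F_\ka[q_n(t_n)](x)$ converges for every $x$. By
Lemma~\ref{lem-filter}, all weak limit points of the bounded sequence
$q_n(t_n)$ have the same filter $F_\ka$. They coincide, because
$q=F_\ka-F_\ka'/(2\Omega_\ka)$. Interlacing two sequences shows that the
limit depends only on $t$ and $q_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-wp}]
Define $\Sf_tq_0$ by Proposition~\ref{prop-weak}, using the smooth data
$P_nq_0$. By lower semicontinuity, the first bound in \eqref{smooth} and
the bound
\begin{equation}\label{roughbound}
  \rho^{(r)}_\ka(\Sf_tq_0)\lesssim\rho^{(r)}_\ka(q_0),\qquad
  \ka\ge\ka_0,\quad q_0\in X^r,\quad s\le r<1,
\end{equation}
are inherited from smooth solutions. In particular, bounded sets have
bounded orbits. Applying Proposition~\ref{prop-weak} at an intermediate
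time gives $\Sf_{t+t'}=\Sf_t\Sf_{t'}$. Weak convergence is metrizable on
bounded sets, so a diagonal argument shows that
$\Sf_{t_n}q_{0,n}\wto\Sf_tq_0$ whenever $t_n\to t$ and $q_{0,n}\wto q_0$,
for rough data as well.

Let $\ka$ be large in terms of a bound for the orbits under
consideration. Lemma~\ref{lem-conv} gives
$B_\ka(\Sf_tq_0)\le\lim B_\ka(P_nq_0)=B_\ka(q_0)$. Since
$q_0=\Sf_{-t}\Sf_tq_0$, equality holds. Finally, assume that
$q_{0,n}\to q_0$ in $X^s$ and $t_n\to t$. Then
\[
  B_\ka(\Sf_{t_n}q_{0,n})=B_\ka(q_{0,n})\longrightarrow B_\ka(q_0)
  =B_\ka(\Sf_tq_0).
\]
By \eqref{roughbound} and Lemma~\ref{lem-lin}\,b),
$\sup_nh_{\ka'}(\Sf_{t_n}q_{0,n})\to0$ as $\ka'\to\infty$.
Lemma~\ref{lem-conv} now shows that $\Sf_{t_n}q_{0,n}\to\Sf_tq_0$ in
$X^s$. The extension is unique because $X^\infty$ is dense.
\end{proof}

\section{Modulation parameters near the multi-solitons}\label{sec-mod}

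In this section we remove the solitons from a potential, and we
determine their positions $y$ and the phase $\alpha$ from what remains.
Our tool is the classical binary Darboux transformation, or double
commutation \cite{Te,SSR}. Let $M=\diag(\mu_j)$ and
$\sigma_3=\diag(1,-1)$. If $u,v$ solve $L_qu=\mu u$ and $L_qv=\la v$
with $\mu\in\R$, then
\begin{equation}\label{lagr}
  (u^*\sigma_3v)'=i(\mu-\la)u^*v .
\end{equation}

\begin{lemma}\label{lem-darb}
Let $q$ be smooth, and let $U$ be a $2\times N$ matrix function with
$L_qU=UM$. Let $S$ be an invertible Hermitian matrix function such that
$S'=U^*U$ and $i(MS-SM)=U^*\sigma_3U$. Put
\[
  \tilde U=US^{-1},\qquad\Pi=US^{-1}U^*,\qquad\tilde q=q-2\Pi_{12}.
\]
Then $L_{\tilde q}\tilde U=\tilde UM$. If $L_qv=\la v$ with
$\la\notin\R$, then $\tilde v=v+i\tilde U(M-\la)^{-1}U^*\sigma_3v$
satisfies $L_{\tilde q}\tilde v=\la\tilde v$.
\end{lemma}

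\begin{proof}
Write $\mathsf q=\bigl(\begin{smallmatrix}0&q\\ \bar q&0
\end{smallmatrix}\bigr)$, so that $U'=-i\sigma_3UM+\mathsf qU$ and
$\tilde{\mathsf q}=\mathsf q+\sigma_3\Pi\sigma_3-\Pi$. Since
$MS^{-1}=S^{-1}M+iS^{-1}U^*\sigma_3US^{-1}$, differentiation gives
$\tilde U'=-i\sigma_3\tilde UM+\tilde{\mathsf q}\tilde U$. Next,
$\tilde v=v-\tilde Uz$ with $z=-i(M-\la)^{-1}U^*\sigma_3v$. We have
$z'=U^*v$ by \eqref{lagr}, and $Mz=\la z-iU^*\sigma_3v$. These identities
give $\tilde v'=(-i\la\sigma_3+\tilde{\mathsf q})\tilde v$.
\end{proof}

By \eqref{lagr}, the assumptions on $S$ hold for $S=\int_{-\infty}^xU^*U$
and $S=1+\int_{-\infty}^xU^*U$ if $U$ decays at $-\infty$, and for
$S=-\int_x^\infty U^*U$ if $U$ decays at $+\infty$. Invertibility follows
from the linear independence of solutions with different $\mu_j$.

Take for instance $q=1$, $S=1+\int_{-\infty}^xU^*U$, and let the columns
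of $U$ be $e^{\nu_j(x-y_j)}(a_j,\bar a_j)^T$. Then $\tilde q=Q_{\mu,y}$,
and $\Gamma$ is a positive definite Gram matrix. As
$\int_x^\infty\tilde U^*\tilde U=S^{-1}$, the columns of $\tilde U$ are
orthonormal eigenfunctions. We also note that, if $q$ is a unimodular
constant and $U,S$ are pure exponentials, then $\tilde q$ is a constant
and the columns of $\tilde U$ are multiples of $e^{\pm\nu_jx}$. This
forces $|\tilde q|^2=\mu_j^2+\nu_j^2=1$. In particular $Q_{\mu,y}\in\Xe$.

\begin{lemma}\label{lem-remove}
Let $p\in\Xe$ have eigenvalues $\mu_1<\dots<\mu_N$ in $(-1,1)$. There
exist $\tilde p\in\Xe$ and a solution of $L_{\tilde p}\tilde U=\tilde UM$,
with nonzero columns in $L^2(-\infty,0)$, such that
\begin{equation}\label{dress}
  p=\tilde p-2\Bigl(\tilde U\Bigl(1+\int_{-\infty}^x\tilde U^*\tilde U
  \Bigr)^{-1}\tilde U^*\Bigr)_{12}.
\end{equation}
Moreover, $B_\ka(p)=B_\ka(\tilde p)+B_\ka(Q_{\mu,y})$ for all $\ka>0$ and
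$y\in\R^N$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem-darb} with the orthonormal eigenfunctions as
columns of $U$, and with $S=-\int_x^\infty U^*U$. The matrix
$\tilde S=-S^{-1}$ satisfies $\tilde S'=\tilde U^*\tilde U$,
$\tilde S(-\infty)=1$ and $\tilde U\tilde S^{-1}\tilde U^*=-\Pi$. This is
\eqref{dress}. If a column of $\tilde U$ vanished, the corresponding
columns of $\tilde S$ and $S$ would be constant, which is absurd.

Since $p\in\Xe$, the decaying solutions coincide at infinity with those
of the limiting constant potentials, up to exponentially small relative
errors, and the same holds for their derivatives. At $-\infty$, the
matrix $\Pi$ therefore decays exponentially. At $+\infty$, it converges
exponentially to the value it would have for pure exponentials. By the
observation preceding the lemma, $\tilde p\in\Xe$.

Let $v\in L^2(0,\infty)$ solve $L_pv=i\ka v$. The matrix that maps $v$ to
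$\tilde v$ tends to the identity at $-\infty$. At $+\infty$ it has a
limit which depends only on $\mu$, $\ka$ and $p(+\infty)$. So $\tilde v$
is the Weyl solution for $\tilde p$. The ratio of fluxes
$\tilde\Phi_\ka/\Phi_\ka$ tends to $1$ at $-\infty$ and, by gauge
invariance, to a positive constant depending only on $\mu,\ka$ at
$+\infty$. For both potentials, $J\to\Delta_\infty^2$ at both ends.
Integrating \eqref{bid}, we see that $B_\ka(p)-B_\ka(\tilde p)$ depends
only on $\mu$ and $\ka$. To evaluate it we take $p=Q_{\mu,y}$, for which
$\tilde p=1$ and $B_\ka(\tilde p)=0$.
\end{proof}

To estimate \eqref{dress} uniformly in the positions, we compactify
them. For $\mathsf t\in[0,1]^N$ and $\mathsf T=\diag(\mathsf t_j)$, let
\[
  \Xi(a,\Gamma,\mathsf t)=1-2a^T(\mathsf T\Gamma+1-\mathsf T)^{-1}
  \mathsf Ta .
\]
The determinant of $\mathsf T\Gamma+1-\mathsf T$ is a convex combination
of the principal minors of $\Gamma$. Hence $\Xi$ is smooth, up to the
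boundary of the cube, for positive definite $\Gamma$. Formula
\eqref{multi} reads
\begin{equation}\label{Xi}
  Q_{\mu,y}(x)=\Xi\bigl(a,\Gamma,\mathsf t^0(x)\bigr),\qquad
  \mathsf t^0_j(x)=\tfrac12\bigl(1+\tanh\nu_j(x-y_j)\bigr).
\end{equation}

\begin{lemma}\label{lem-dress}
In the setting of Lemma~\ref{lem-remove}, assume that
$\varepsilon:=\rho_1(\tilde p)$ is small. Then
$p=e^{i\alpha}(Q_{\mu,y}+W)$ for some $y\in\R^N$ and some real $\alpha$,
with $\|\alpha'\|_{L^2}+\|W\|_{H^s}\le C\varepsilon$. The smallness
condition and $C$ are locally uniform in $\mu$.
\end{lemma}

\begin{proof}
The modulus $|P\tilde p|$ is uniformly close to one. Let $\alpha$ be a
continuous argument of $P\tilde p$. Then $\tilde p=e^{i\alpha}(1+w)$,
with $\|\alpha'\|_{L^2}+\|w\|_{H^s}\lesssim\varepsilon$. For a real
spectral parameter $\la=\sin\beta\in(-1,1)$, the function
$u=e^\tau(e^{i\theta/2},e^{-i\theta/2})^T$, with
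$\theta=\alpha-\beta+\vartheta$, solves $L_{\tilde p}u=\la u$ provided
that
\begin{equation}\label{pruf}
  \vartheta'=-\alpha'-2\la+2\Im\bigl((1+w)e^{i\beta-i\vartheta}\bigr),
  \qquad\tau'=\Re\bigl((1+w)e^{i\beta-i\vartheta}\bigr).
\end{equation}
The linearization of the first equation at $\vartheta=\alpha'=w=0$ is
$\partial_x+2\cos\beta$, an isomorphism from $H^{1+s}$ onto $H^s$. The
implicit function theorem gives a solution, smooth in $\la$, with
\[
  \|\vartheta\|_{H^{1+s}}+\|\partial_\la\vartheta\|_{H^{1+s}}
  +\|\tau'-\cos\beta\|_{H^s}\lesssim\varepsilon .
\]
In particular $u$ decays exponentially at $-\infty$. Denote by
$\theta_j,\tau_j$ the functions obtained for $\la=\mu_j$. The $j$th
column of $\tilde U$ is a multiple of the corresponding $u$. We absorb
the modulus of the factor into $\tau_j$; its phase does not affect
\eqref{dress}.

By \eqref{lagr}, and because \eqref{pruf} implies
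$(e^{2\tau}\partial_\la\theta)'=-|u|^2$, the entries of
$\int_{-\infty}^x\tilde U^*\tilde U$ are
$e^{\tau_j+\tau_k}\Gamma_{jk}(x)$, where
\[
  \Gamma_{jk}(x)=\frac{2\sin((\theta_k-\theta_j)/2)}{\mu_j-\mu_k}\quad
  (j\ne k),\qquad\Gamma_{jj}(x)=-\partial_\la\theta(x,\mu_j).
\]
Thus \eqref{dress} becomes
\[
  p=e^{i\alpha}\Bigl(w+\Xi\bigl(a(x),\Gamma(x),\mathsf t(x)\bigr)\Bigr),
  \qquad a_j(x)=e^{i(\theta_j-\alpha)/2},\quad
  \mathsf t_j=\tfrac12(1+\tanh\tau_j).
\]
The functions $a(x)$ and $\Gamma(x)$ differ from the constants in
\eqref{multi} by $\mathcal O(\varepsilon)$ in $H^{1+s}$.

Choose $y_j$ such that $\tau_j(y_j)=0$. On a unit interval at distance
$\ell$ from $y_j$, the function $\tau_j-\nu_j(x-y_j)$ has $H^{1+s}$ norm
$\mathcal O(\varepsilon(1+\ell^{1/2}))$. Consequently,
$\mathsf t_j-\mathsf t_j^0$ has norm
$\mathcal O(\varepsilon e^{-\nu_j\ell})$ there, and
$\|\mathsf t-\mathsf t^0\|_{H^{1+s}}\lesssim\varepsilon$. All arguments
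of $\Xi$ are bounded in $\A$, uniformly in $y$. By the mean value formula
and (P1), the function $\Xi(a(x),\Gamma(x),\mathsf t(x))-Q_{\mu,y}(x)$ is
$\mathcal O(\varepsilon)$ in $H^{1+s}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-main}]
By Lemma~\ref{lem-remove}, $e=\Lambda_\ka(\tilde p)$. By
Lemma~\ref{lem-id}, $0\le\Lambda_{\ka_j}(\tilde p)\le e$ for all $j$. We
do not know a priori that $\tilde p$ is small, so we descend from high
frequencies. By Lemma~\ref{lem-lin}, there is $\eta_2\in(0,\eta_1]$ such
that $\eta_{2\ka'}\le\eta_2$ implies $\eta_{\ka'}\le\eta_1$, and we have
$\eta_{\ka_j}(\tilde p)\le\eta_2$ for large $j$. Suppose that
$\eta_{\ka_{j+1}}(\tilde p)\le\eta_2$. Then Proposition~\ref{prop-coer}
applies at the scale $\ka_j$ and gives
$\rho_{\ka_j}(\tilde p)^2\lesssim e$. Hence
$\eta_{\ka_j}(\tilde p)\le\ka^{-1}+Ce^{1/4}\le\eta_2$, if
$\ka\ge2/\eta_2$ and $e$ is small. By induction we reach $j=0$, and
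Lemma~\ref{lem-lin}\,c) gives $\rho_1(\tilde p)^2\le C(\ka)e$.
Lemma~\ref{lem-dress} concludes the proof.
\end{proof}

\section{Proof of orbital stability}\label{sec-stab}

Proposition~\ref{prop-main} concerns potentials in $\Xe$, and their own
eigenvalues. The following lemma lets us pass to the general case.

\begin{lemma}\label{lem-approx}
Let $-1/2<s<0$.\\[1mm]
{\bf a)} The set $\Xe$ is dense in $X^s$.\\[1mm]
{\bf b)} If $p_n\to q$ in $X^s$, there are real functions $\varphi_n$ such
that $\varphi_n'\to0$ in $L^2$ and $e^{i\varphi_n}p_n-q\to0$ in $H^s$.\\[1mm]
{\bf c)} If $p_n,q\in X^\infty$ and $p_n\to q$ in $X^s$, each eigenvalue
of $L_q$ in $(-1,1)$ is a limit of eigenvalues of $L_{p_n}$.\\[1mm]
{\bf d)} If $\mu'$ is close to $\mu$, then
$Q_{\mu',y}=e^{i\alpha}(Q_{\mu,y}+W)$ with
$\|\alpha'\|_{L^2}+\|W\|_{L^2}\le C|\mu'-\mu|$, uniformly in $y$.
\end{lemma}

\begin{proof}
a) For $q\in X^\infty$, write $q=|q|e^{i\varphi}$ near $\pm\infty$, and cut
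off $|q|-1$ and $\varphi'$ smoothly outside a large interval.

b) Choose $R$ such that $|Pq|\ge1/2$ for $|x|\ge R$. We have
$|Pp_n|\to|Pq|$ uniformly. For $|x|\ge R$, let $\varphi_n$ be the continuous
argument of $Pq/Pp_n$ with $\varphi_n(\pm R)\to0$, and extend it affinely to
$[-R,R]$. By dominated convergence, $\varphi_n'\to0$ in $L^2$. Moreover
$e^{i\varphi_n}Pp_n-Pq\to0$ in $L^2$, since its modulus is
$\bigl||Pp_n|-|Pq|\bigr|$ for $|x|\ge R$. Finally,
$e^{i\varphi_n}(p_n-Pp_n)\to q-Pq$ in $H^s$ by (P2).

c) Up to a constant factor, the Herglotz function $i(1+fg)/(1-fg)$ at
$x=0$ is the trace of the Weyl--Titchmarsh matrix \cite{CG}. Its measure
is carried by the spectrum and has an atom at each eigenvalue. By
Lemma~\ref{lem-filter} and Vitali's theorem, the functions built from
$p_n$ converge to the one built from $q$, so their measures converge
vaguely. Any neighborhood of an eigenvalue of $L_q$ therefore meets the
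spectrum of $L_{p_n}$ for large $n$. That spectrum is discrete in
$(-1,1)$, because $L_{p_n}^2-(1-\partial_x^2)$ is a multiplication
operator vanishing at infinity.

d) Write $\Xi_\mu(\mathsf t)$ for the function in \eqref{Xi}. At each
vertex of the cube, its value is the limit at $+\infty$ of a
multi-soliton built from a subset of the $\mu_j$, hence has modulus one.
Let $\varphi(\mathsf t)=\mathcal O(|\mu'-\mu|)$ be the real multi-affine
function such that $\Xi_{\mu'}-e^{i\varphi}\Xi_\mu$ vanishes at the
vertices. This difference is $\mathcal O(|\mu'-\mu|)$ in $C^1$. At
$\mathsf t=\mathsf t^0(x)$, it is thus bounded by
$C|\mu'-\mu|\sum\sech^2\nu_j(x-y_j)$. Replacing $\nu_j$ by $\nu_j'$
changes $\mathsf t^0$ by $\mathcal O(|\mu'-\mu|)$ in $L^2$. We take
$\alpha=\varphi(\mathsf t^0(x))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-stab}]
Let $q_{0,n}\to Q$, let $t_n\in\R$ be arbitrary, and put
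$q_n=\Sf_{t_n}q_{0,n}$. It suffices to prove that
\begin{equation}\label{goal}
  q_n=e^{i\alpha_n}(Q_n+W_n),\qquad Q_n=Q_{\mu,y_n},\qquad
  \|\alpha_n'\|_{L^2}+\|W_n\|_{H^s}\to0 .
\end{equation}
Note that $e^{i\alpha}$ is a multiplier of $H^\sigma$ for
$|\sigma|\le1$, with norm controlled by $\|\alpha'\|_{L^2}$. Errors of
the type allowed in \eqref{goal} can therefore be composed.

\smallskip\noindent{\bf Step 1: $-1/2<s<0$.}
By Theorem~\ref{thm-wp} and Lemma~\ref{lem-approx}\,b), we may assume
that $q_{0,n}\in X^\infty$. Fix $\ka$ large enough for
Proposition~\ref{prop-main}, and so that $\eta_\ka\le\eta_1/2$ along all
trajectories. By Lemma~\ref{lem-approx}\,c), the operator $L_{q_{0,n}}$,
hence also $L_{q_n}$, has $N$ eigenvalues converging to
$\mu_1,\dots,\mu_N$. By Corollary~\ref{cor-apriori} and
Lemmas~\ref{lem-conv} and \ref{lem-remove},
\[
  \Lambda_\ka(q_n)=\Lambda_\ka(q_{0,n})\longrightarrow\Lambda_\ka(Q)
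  =\Lambda_\ka(Q_{\mu,0}).
\]
Using Lemma~\ref{lem-approx}\,a), b), c), we choose $p_n\in\Xe$ so close
to $q_n$ that $L_{p_n}$ has eigenvalues $\mu^{(n)}\to\mu$, that
$\Lambda_\ka(p_n)\to\Lambda_\ka(Q_{\mu,0})$, and that it suffices to prove
\eqref{goal} for $p_n$. By \eqref{Xi}, $Q_{\mu^{(n)},0}\to Q_{\mu,0}$ in
$X^s$. Hence $\Lambda_\ka(p_n)-\Lambda_\ka(Q_{\mu^{(n)},0})\to0$, and
\eqref{goal} follows from Proposition~\ref{prop-main} and
Lemma~\ref{lem-approx}\,d).

\smallskip
In the remaining steps we fix $s\in(-1/2,0)$ and assume that
$q_{0,n}\to Q$ in $X^r$, where $0\le r\le1$. Then \eqref{goal} holds, and
we must show that $W_n\to0$ in $H^r$. By \eqref{Xi}, the norms
$\|Q_n\|_{L^\infty}$ and $\|Q_n'\|_{H^1}$ are bounded.

\smallskip\noindent{\bf Step 2: $0\le r<1$.}
The function $(P_\ka-P)q_{0,n}$ is bounded in $L^2$ and is
$\mathcal O(\ka^{(1-r)/2})$ in $L^\infty$. It follows that
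$\sup_n\rho^{(r)}_\ka(q_{0,n})\to0$ as $\ka\to\infty$. Given
$\epsilon>0$, estimate \eqref{roughbound} provides $\ka$ such that
$\|q_n-P_\ka q_n\|_{H^r}\le\epsilon$ for all $n$. In the decomposition
\[
  W_n=e^{-i\alpha_n}(q_n-P_\ka q_n)+\bigl(e^{-i\alpha_n}P_\ka q_n-Q_n\bigr),
\]
the first term is $\mathcal O(\epsilon)$ in $H^r$. The second term is
bounded in $H^s$ and its derivative is bounded in $L^2$, so it is
bounded in $H^1$. Since $W_n\to0$ in $H^s$, we get
$\lims\kern0pt up\|W_n\|_{H^r}\lesssim\epsilon$.

\smallskip\noindent{\bf Step 3: $r=1$.}
The energy is conserved, so $W_n'$ is bounded in $L^2$. By interpolation,
$W_n\to0$ in $L^2\cap L^\infty$. Expanding the energy and integrating the
term $\bar Q_n'W_n'$ by parts, we find
\[
  \HH(q_n)=\HH(Q_n)+\|W_n'\|_{L^2}^2+o(1).
\]
As $\HH(q_n)=\HH(q_{0,n})\to\HH(Q)=\HH(Q_n)$, we conclude that $W_n'\to0$
in $L^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-black}]
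a) We apply Theorem~\ref{thm-stab} with $N=1$ and $\mu=0$. After a
translation and a phase rotation, $\Sf_tq_0=e^{i\alpha}(u_0+W)$ with
$\alpha(0)=0$, so that $|\alpha(x)|\le\epsilon|x|^{1/2}$. The functions
$e^{i\alpha}W\in H^s$, and
\[
  (e^{i\alpha}u_0)'-u_0'=i\alpha'e^{i\alpha}u_0+(e^{i\alpha}-1)u_0'\in L^2,
  \qquad P(e^{i\alpha}u_0)-e^{i\alpha}Pu_0\in L^2\cap L^\infty,
\]
all have norms $\mathcal O(\epsilon)$. Hence
$d_s(e^{i\alpha}(u_0+W),u_0)\lesssim\epsilon$.

b) Choose $\phi$ such that $\hat\phi\in C_c^\infty(1,4)$ is nonnegative,
and positive at $3/2$ and $3$. Then $\int|\phi|^2\phi\dd x>0$. For $a>0$,
let $w$ solve $iw_t+w_{xx}=2|w|^2w$ with $w(0)=a\phi$. Since
$\frac{\mathrm d}{\mathrm dt}\int w=-2i\int|w|^2w$, there is $t_0>0$ such
that $z:=\int w(t_0)\dd x\ne0$. Let $q_n$ be the smooth solution of
\eqref{gp} with $q_n(x,0)=u_0(x)+an\phi(nx)$. Then
$d_s(q_n(0),u_0)\lesssim an^{s+1/2}$.

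The function $w_n(x,t)=n^{-1}(q_n-u_0)(x/n,t/n^2)$ has the same initial
value as $w$. It solves the same equation, up to linear and quadratic
terms whose coefficients are $\mathcal O(1/n)$ in $W^{1,\infty}$. By
Gronwall's lemma in the space $\{v\in H^1:xv\in L^2\}$, we have
$w_n(t_0)\to w(t_0)$ in $L^1$. Put $t_n=t_0/n^2$. Then
$q_n(t_n)-u_0=nw_n(n\,\cdot,t_0)$ has a Fourier transform, normalized by
$\hat v(0)=\int v$, that converges pointwise to $z$. The modulus of the
Fourier transform of $u_0'$ is unchanged by translations and phase
rotations. Fatou's lemma thus gives
\[
  \liminf_{n\to\infty}\operatorname{dist}_s(q_n(t_n))^2\,\gtrsim\,
  \int_\R\bigl(|z||k|-2|\widehat{u_0'}(k)|\bigr)_+^2(1+k^2)^{s-1}\dd k .
\]
The right-hand side is positive, and it is infinite if $s=-1/2$. For
$s<-1/2$ we take $a=1$. For $s=-1/2$ we let $a\to0$ and extract a
diagonal sequence.
\end{proof}

\begin{remark}
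Our argument uses only conserved quantities, so it does not follow the
positions $y$ in time, and $\delta$ in Theorem~\ref{thm-stab} is not
quantified. The quadratic bound in Proposition~\ref{prop-main} suggests
that $\delta$ can be taken proportional to $\epsilon$, but we have not
proved this.
\end{remark}

\end{document}
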